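\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[Bounded orbits on submanifolds]{Bounded orbits of diagonalizable flows on smooth submanifolds of $\SL_n(\RR)/\SL_n(\ZZ)$}
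\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a diagonalizable flow and a sufficiently smooth submanifold $M$ of $\SL_n(\RR)$, we prove that the points with bounded trajectories are thick in $M\Lambda$ for every lattice $\Lambda$ if and only if no open piece of $M$ lies in an unstable Schubert variety. They are hyperplane absolute winning whenever $M$ is $C^\infty$ and has finite order of contact with these varieties.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results}
Let $G=\SL_n(\RR)$ and $\Gamma=\SL_n(\ZZ)$, so that $G/\Gamma$ is the space of unimodular lattices in $\RR^n$. Let $F=\{g_t:t\in\RR\}$ be a one-parameter subgroup of $G$ that is diagonalizable over $\mathbb C$, and put $F^{\pm}=\{g_{\pm t}:t\ge0\}$. We write $E(F)$ and $E(F^\pm)$ for the sets of lattices with bounded orbits under $F$ and $F^\pm$.

By a theorem of Kleinbock and Margulis \cite{KM1}, $E(F)$ is \emph{thick}: it has full Hausdorff dimension in every nonempty open set. An, Guan and Kleinbock \cite{AGK} conjectured that it is hyperplane absolute winning (HAW), and proved this for $n=3$. Guan and W.~Wu \cite[Theorems 1.2 and 1.3]{GW} proved it for all $n$ when $g_1$ has exactly one eigenvalue of modulus less than $1$ and at least $n-2$ of maximal modulus. They also treated the orbits of the expanding horospherical subgroup $H(F^+)$. C.~Wu \cite{W2} has now established both statements for all lattices in Lie groups and all Ad-diagonalizable flows, together with a version for the unit tangent spheres of locally symmetric spaces.

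Each of these results finds bounded orbits on a particular submanifold. Our aim is to determine all the submanifolds of $G$ on which this can be done. For a submanifold $M\subset G$ of positive dimension and $\Lambda\in G/\Gamma$, set
\[
E_M(\Lambda):=\{g\in M: g\Lambda\in E(F^+)\}.
\]
There is an evident obstruction. Let $W\subset\RR^n$ be a subspace of dimension $0<j<n$, and let $w\in\bigwedge^j\RR^n$ be the exterior product of a basis of $W$. We call the algebraic set
\[
Z_W:=\{g\in G: g_tgw\to0\text{ as }t\to+\infty\}
\]
an \emph{unstable variety}. If $W$ is spanned by vectors of $\Lambda$, then $g_tg\Lambda$ diverges for every $g\in Z_W$. These sets are lifts of finite unions of the unstable Schubert varieties of P.~Yang \cite{Y}, which generalize the constraining pencils of Aka, Breuillard, Rosenzweig and de Saxc\'e \cite{ABRS}. In those papers and in \cite{BS} they govern the behavior of almost every point of an analytic manifold. We show that they are also the only obstruction to the abundance of bounded orbits, with no need for analyticity.

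\begin{theorem}\label{main1}
There is an integer $\nu=\nu(n)$ such that, for every diagonalizable $F$ and every $C^\nu$ submanifold $M\subset G$, the following are equivalent.
\begin{enumerate}
\item $E_M(\Lambda)$ is thick in $M$ for every $\Lambda\in G/\Gamma$.
\item $E_M(\Lambda)$ is dense in $M$ for every $\Lambda\in G/\Gamma$.
\item No nonempty open subset of $M$ lies in an unstable variety.
\item There is an open dense subset of $M$ on which $E_M(\Lambda)$ is HAW for every $\Lambda\in G/\Gamma$.
\end{enumerate}
\end{theorem}

Let $S\subset\bigwedge^j\RR^n$ be the space of vectors that $g_t$ sends to $0$ as $t\to+\infty$. We say that a $C^\infty$ submanifold $M$ has \emph{infinite contact} with $Z_W$ at a point if the map $M\ni g\mapsto gw\bmod S$ vanishes to infinite order there.

\begin{theorem}\label{main2}
Let $F$ be diagonalizable and let $M\subset G$ be a $C^\infty$ submanifold. Let $M_\infty$ be the set of points at which $M$ has infinite contact with some unstable variety. Then $E_M(\Lambda)\cup M_\infty$ is HAW on $M$ for every $\Lambda\in G/\Gamma$.

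In particular, if $M$ is connected and analytic, exactly one of the following holds.
\begin{enumerate}
\item $E_M(\Lambda)$ is HAW on $M$ for every $\Lambda$.
\item $M$ lies in an unstable variety, and $E_M(\Lambda)$ is empty for a dense set of $\Lambda$.
\end{enumerate}
\end{theorem}

For manifolds defined over $\QQ$ the dichotomy holds for a single lattice.

\begin{corollary}\label{rational}
Let $F$ be diagonal, and let $M\subset G$ be a connected analytic submanifold whose Zariski closure is defined over $\QQ$. Then either $E_M(\ZZ^n)$ is HAW on $M$, or $g_tg\ZZ^n$ diverges as $t\to+\infty$ for every $g\in M$.
\end{corollary}

Since HAW sets are stable under intersection, both theorems also hold for $E(F)$, if one uses the unstable varieties of $F^+$ and $F^-$ together.

No $Z_W$ is all of $G$. Moreover, $Z_W$ is left invariant under the parabolic group $P$ of those $g$ for which $\{g_tgg_{-t}:t\ge0\}$ is bounded. As $PH(F^+)$ and $P\,\mathrm{SO}(n)$ are dense in $G$, Theorem \ref{main2}(1) holds for $M=G$, $H(F^+)$ and $\mathrm{SO}(n)$. The first two cases are the theorems of \cite{GW} without the condition on eigenvalues, that is, the case $\SL_n(\RR)/\SL_n(\ZZ)$ of the homogeneous results of \cite{W2}.

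We stress that no expansion is assumed. A $\Lambda$-rational subspace may keep bounded covolume along all of $g_tM\Lambda$. For Liouville $\Lambda$, infinitely many different subspaces may do so over longer and longer intervals of time.

\subsection{Connection to number theory}
Let $n=a+b$, and let $\br\in\RR^a$ and $\bs\in\RR^b$ be \emph{weights}, that is, vectors with positive entries of sum $1$. Put
\begin{equation}\label{weights}
g_t=\diag(e^{r_1t},\dots,e^{r_at},e^{-s_1t},\dots,e^{-s_bt}),\qquad
u_Y=\begin{pmatrix}I_a&Y\\0&I_b\end{pmatrix}.
\end{equation}
By \cite[Theorem 2.5]{Kl}, the set $\Bad(\br,\bs)$ of weighted badly approximable matrices consists of those $Y$ with $u_Y\ZZ^n\in E(F^+)$. It is HAW by Beresnevich, Nesharim and L.~Yang \cite{BNY1} for $b=1$, and by C.~Wu \cite{W1} in general. For $b=1$ it is also HAW on nondegenerate analytic curves \cite{BNY2}. Datta and Shao \cite{DS} extended this to nondegenerate analytic manifolds, and to affine subspaces satisfying a Diophantine condition. Theorem \ref{main2} applies to matrices and to smooth manifolds.

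\begin{corollary}\label{matrices}
\begin{enumerate}
\item Let $M$ be a $C^\infty$ manifold of $a\times b$ matrices. Suppose that no nontrivial linear combination of $1$ and the minors of $Y$ vanishes to infinite order at a point of $M$. Then $\Bad(\br,\bs)\cap M$ is HAW on $M$ for all weights $\br,\bs$.
\item For every real $a\times a$ matrix $A$ and every weight $\br$, the set $\{x\in\RR:A+xI_a\in\Bad(\br,\br)\}$ is HAW.
\end{enumerate}
\end{corollary}

Part (2) is an instance without expansion. It requires no Diophantine condition on $A$.

\begin{remark}
We do not determine the best value of $\nu$, but $\nu=1$ is not enough (Remark \ref{c1}). The winning statements pass to arithmetic quotients of semisimple $\QQ$-subgroups of $\SL_n$, since these embed properly in $G/\Gamma$. We do not claim an exact criterion for such quotients, and we do not treat nonarithmetic ones.
\end{remark}

\subsection{Structure of the paper}
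Section 2 gives a criterion for a set to be avoidable in the hyperplane games. In Section 3 we state the main technical result, Theorem \ref{main3}, and attach heights and speeds to rational subspaces of the matrix algebra. Section 4 shows that the resulting critical scales are sparse. Theorem \ref{main3} is proved in Section 5, and the results above are deduced in Section 6.

The proofs in \cite{BNY1,BNY2,DS,W1,W2} apply quantitative nondivergence to auxiliary diagonal actions. Ours uses neither. If a rational vector stays short over a small ball of $M$, then the velocity of $M$ is close to the stabilizer of that vector. A minimal rational subspace with this property is isolated, so either Alice can foresee it, or it was already present at a coarse scale. The passage to a minimal, hence isolated, rational object is the idea behind the linearization of Dani and Margulis \cite{DM} and its effective form \cite{LMMS}. The use of polynomial-like behavior on balls comes from \cite{KM2}, and the control of a whole hierarchy of depths in the cusp appears in \cite{BNY1}.

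\section{Schmidt games}

\subsection{Hyperplane absolute game}
Fix $\beta\in(0,\frac13)$. In the game of \cite{BFKRW}, Bob names nested closed balls $B_i\subset\RR^d$ with radii $\rho_{i+1}\ge\beta\rho_i$. After seeing $B_i$, Alice names a neighborhood of width at most $\beta\rho_i$ of an affine hyperplane, which $B_{i+1}$ must avoid. A set is \emph{HAW} if, for every $\beta$, Alice can force $\bigcap B_i$ to meet it. It is HAW on an open set $U$ if she can do so whenever $B_0\subset U$. On a manifold the notion is defined through charts.

\begin{lemma}[\cite{BFKRW,KW}]
On a $C^1$ manifold, the HAW property is local and is invariant under $C^1$ diffeomorphisms. HAW sets are thick, and countable intersections of HAW sets are HAW.
\end{lemma}

We call a subset of $\RR^d$ \emph{negligible} if its complement is HAW. Subsets and countable unions of negligible sets are negligible.

\subsection{Hyperplane potential game}
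This game has parameters $\beta\in(0,1)$ and $\gamma>0$. Bob again names nested balls with $\rho_{i+1}\ge\beta\rho_i$, now with no further restriction. Alice answers $B_i$ with countably many hyperplane neighborhoods whose widths $\delta_k$ satisfy $\sum_k\delta_k^\gamma\le(\beta\rho_i)^\gamma$. She wins if $\bigcap B_i$ meets the target set or one of her neighborhoods. One may assume that $\rho_i\to0$ \cite[Remark 2.4]{AGK}.

\begin{lemma}[{\cite[Theorem C.8]{FSU}}]\label{hpw}
A subset of $\RR^d$ is HAW if and only if Alice wins the potential game with this target for all $\beta$ and $\gamma$.
\end{lemma}

Fix $N\in\NN$ and $A\ge1$. For integers $s\ge0$ and $m\ge1$, call $\Delta\subset\RR^d$ an \emph{$(s,m)$-obstacle} if there are $z\in\RR^d$ and a $C^{N+1}$ map $f$ from the closed unit ball to a Euclidean space with the following properties. All derivatives of $f$ of order at most $N+1$ are bounded by $A$, and for each $x\in\Delta$ the point $y=e^s(x-z)$ satisfies
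\[
|y|\le1,\qquad \|f(y)\|\le e^{-m/2},\qquad \max_{|\alpha|\le N}\|\partial^\alpha f(y)\|\ge A^{-1}.
\]

\begin{lemma}\label{obstacles}
For all $s$ and $m$, let $\sD(s,m)$ be a family of $(s,m)$-obstacles, of which at most $A\exp(m^{3/4})$ meet any given ball of radius $e^{-s}$. Then the set of points that lie in a member of $\bigcup_s\sD(s,m)$ for infinitely many $m$ is negligible.
\end{lemma}

\begin{proof}
Put $\delta_j=\exp(-4^{-j-1}m)$ for $0\le j\le N$, and let $m$ be so large that $\delta_N<A^{-1}$. Consider an $(s,m)$-obstacle $\Delta$ in the coordinate $y$, and let $M_j(y)=\max_{|\alpha|=j}\|\partial^\alpha f(y)\|$. At each point of $\Delta$ we have $M_0\le\delta_0$, while $M_j>\delta_j$ for some $j\le N$. Since $\delta_{j-1}=\delta_j^4$, the obstacle is covered by the sets
\[
\Delta_j=\Delta\cap\{M_{j-1}\le\delta_j^4,\ M_j>\delta_j\},\qquad 1\le j\le N.
\]
Let $B$ be a ball of radius at most $\delta_j^2$ containing a point $y_0\in\Delta_j$. Choose $|\alpha|=j-1$ and a unit vector $e$ such that $u=\langle\partial^\alpha f,e\rangle$ has $|\nabla u(y_0)|>\delta_j$. As $|u|\le\delta_j^4$ on $\Delta_j$, Taylor's formula gives $\nabla u(y_0)\cdot(y-y_0)=O(\delta_j^4)$ for $y\in\Delta_j\cap B$. Thus $\Delta_j\cap B$ lies within $O(\delta_j^3)$ of a hyperplane.

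Now play the potential game. Given $\beta$, $\gamma$ and $\rho_0$, Alice fixes a large $m_0$. For each $(s,m,j)$ with $m\ge m_0$, she acts at the first turn $i$ with $\rho_i\le e^{-s}\delta_j^2$. She covers each nonempty set $\Delta_j\cap B_i$, $\Delta\in\sD(s,m)$, by a hyperplane neighborhood of width $O(e^{-s}\delta_j^3)$.

If $m_0$ is large then $i\ge1$, so $\rho_i>\beta e^{-s}\delta_j^2$. Hence the widths are $O_\beta(\delta_N\rho_i)$, and only $O_\beta(1)$ values of $s$ correspond to a given $(i,m,j)$. The cost of the $i$-th move is therefore
\[
O_{\beta,\gamma}\Big(\rho_i^\gamma\sum_{m\ge m_0}\exp\big(m^{3/4}-\gamma4^{-N-1}m\big)\Big),
\]
which is at most $(\beta\rho_i)^\gamma$ for large $m_0$. If the outcome lies in an obstacle with $m\ge m_0$, it lies in one of Alice's neighborhoods. Lemma \ref{hpw} completes the proof.
\end{proof}

\begin{lemma}\label{zeros}
The zeros of finite order of a $C^\infty$ function on an open subset of $\RR^d$ form a negligible set.
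\end{lemma}

\begin{proof}
This set is a countable union of sets each of which, for suitable $N$, $A$ and $s$, is an $(s,m)$-obstacle for every $m$.
\end{proof}

\section{Converting to a linear setting}
In Sections 3--5 the matrices $g_t$ are diagonal. Let $\fg$ be the space of all real $n\times n$ matrices, and put $p=n^2$. The group $G$ acts on $\fg$ by conjugation, preserving volume. It therefore acts on the full exterior algebras
\[
V=\textstyle\bigwedge\fg,\qquad R=\bigwedge(V^{\oplus p}),
\]
and we regard $\fg\subset V\subset R$. All these actions are written $\zeta\mapsto g\zeta$. The derived action of $Y\in\fg$ on $V$ is written $\xi\mapsto Y\cdot\xi$. The matrix units induce bases of these spaces consisting of eigenvectors of $g_t$. We use these bases to define the Euclidean norms and the lattices $\fg_\ZZ$, $V_\ZZ$ and $R_\ZZ$.

Let $U\subset\RR^d$ be open, let $N\ge1$, and let $\varphi:U\to G$ be of class $C^{N+2}$. Put $\Phi=g_t\varphi$, and let $\omega_i:U\to\fg$ be the matrix product $\varphi^{-1}\partial_i\varphi$. Then
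\begin{equation}\label{derivative}
\partial_i(\Phi\xi)=\Phi(\omega_i\cdot\xi)=(\Phi\omega_i)\cdot(\Phi\xi),\qquad\xi\in V.
\end{equation}
The \emph{test functions of time $t$} are the maps $\Phi\zeta$ with $0\neq\zeta\in R$, and the maps
\[
f_{\xi,\kappa}=\big(\Phi\xi,\ e^{-\kappa}\Phi(\omega_1\wedge\xi),\dots,e^{-\kappa}\Phi(\omega_d\wedge\xi)\big),\qquad 0\ne\xi\in V,\quad 0\le\kappa\le\infty.
\]
For a test function $f$, a point $x\in U$ and a scale $s\ge0$, put
\[
[f]_{x,s}=\max_{|\alpha|\le N}\big(\log\|\partial^\alpha f(x)\|-|\alpha|s\big),\qquad [f]_{x,\infty}=\log\|f(x)\|.
\]
A closed ball $K$ whose double $2K$ lies in $U$ is \emph{regular} if there are $c,C>0$ such that the following hold for all $x\in K$ and $t\ge0$.
\begin{itemize}
\item[(R1)] $[\Phi\zeta]_{x,ct}\ge\log\|\zeta\|-C$ for all nonzero $\zeta\in R$.
\item[(R2)] $\log\|\partial^\alpha f(y)\|\le[f]_{x,ct}+Nct+C$ for all test functions $f$ of time $t$, all $|\alpha|=N+1$ and all $y\in2K$.
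\end{itemize}

\begin{theorem}\label{main3}
If $K$ is regular, then $\{x\in K:\varphi(x)\Lambda\notin E(F^+)\}$ is negligible for every $\Lambda\in G/\Gamma$.
\end{theorem}

Replacing $\varphi$ by $\varphi g$ does not change the set of test functions, and it preserves regularity. So we assume $\Lambda=\ZZ^n$.

Until the end of Section 5, $K$ is a fixed regular ball. Implied constants may depend on $F$, $\varphi$, $K$, $N$, $c$ and $C$, and on nothing else. Unless stated otherwise, $x\in K$, the time $t$ is an integer exceeding a large constant $t_0$, and all scales are at least $ct$. We usually omit $x$ and $t$ from the notation.

\subsection{Test functions}
The function $s\mapsto[f]_s$ is nonincreasing and $N$-Lipschitz, and it equals $[f]_\infty$ for large $s$. We say that $f$ \emph{moves} at scale $s$ if $[f]_s>[f]_\infty$. The maximum defining $[f]_s$ is then attained at some $\alpha\ne0$, so
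\begin{equation}\label{slope}
[f]_{s'}\ge[f]_s+(s-s')\qquad\text{if $f$ moves at scale $s$ and $s'\le s$}.
\end{equation}

\begin{lemma}\label{poly}
Let $f$ be a test function of time $t$, let $ct\le s<\infty$, and put $\tilde f(y)=e^{-[f]_s}f(x+e^{-s}y)$ for $|y|\le1$.
\begin{enumerate}
\item The derivatives of $\tilde f$ of order at most $N+1$ are $O(1)$, and we have $\max_{|\alpha|\le N}\|\partial^\alpha\tilde f(y)\|\asymp1$ for all $y$. In particular $[f]_{x',s}=[f]_{x,s}+O(1)$ when $|x'-x|\le e^{-s}$.
\item Outside a set occupying at most one tenth of the unit ball, we have $\|\tilde f\|\asymp1$, and also $\|\nabla\tilde f\|\asymp1$ if $f$ moves at scale $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $[f]_{ct}\le[f]_s+N(s-ct)$. By (R2), the derivatives of $\tilde f$ of order $N+1$ are thus at most $e^{C-s}$. Hence $\tilde f$ is within $O(e^{-ct_0})$, in the $C^{N+1}$ norm, of its Taylor polynomial $P$ of degree $N$ at $0$. This polynomial satisfies $\max_\alpha\|\partial^\alpha P(0)\|=1$, and the maximum is attained at some $\alpha\ne0$ if $f$ moves. By compactness, the assertions hold uniformly for such polynomials. They persist for $\tilde f$ once $t_0$ is large.
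\end{proof}

By (2), given at most four test functions, there is a point of $B(x,e^{-s})$ that avoids all their exceptional sets. We call such a point \emph{typical} for them.

\subsection{Attaching heights and speeds}
For a rational subspace $\fl\subset\fg$, let $\xi_\fl\in V_\ZZ$ be the exterior product of a basis of $\fl\cap\fg_\ZZ$, with $\xi_{\{0\}}=1$. Put
\[
H^\kappa_\fl(s)=[f_{\xi_\fl,\kappa}]_s,\qquad h_\fl=H_\fl^\infty,\qquad k_\fl=H^0_\fl,\qquad v_\fl=k_\fl-h_\fl.
\]
We call $h_\fl(s)=[\Phi\xi_\fl]_s$ the \emph{height} and $v_\fl(s)$ the \emph{speed} of $\fl$. Clearly
\begin{equation}\label{max}
h_\fl\le H^\kappa_\fl=\max(h_\fl,\,k_\fl-\kappa)+O(1).
\end{equation}
We also define the \emph{depth}
\[
D(s)=\max\{-[\Phi\zeta]_s:0\ne\zeta\in R_\ZZ\}.
\]
Then $0\le D(s)\le D(\infty)$ and $h_\fl(s)\ge-D(s)$. Condition (R1) gives $D(ct)=O(1)$.

\begin{lemma}\label{speed}
Let $ct\le s<\infty$, and let $\fl,\fm$ be rational subspaces.
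\begin{enumerate}
\item If $\fm\subset\fl$, then $v_\fl(s)\le v_\fm(s)+O(1)$.
\item If $0\ne\eta\in V$, $\fl\cdot\eta=0$ and $\Phi\eta$ moves at scale $s$, then $v_\fl(s)\ge s-O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At every point,
\[
\theta_\fl:=\frac{\|f_{\xi_\fl,0}\|}{\|\Phi\xi_\fl\|}=\Big(1+\sum_i\dist(\Phi\omega_i,\Phi\fl)^2\Big)^{1/2}.
\]
At a typical point, $\log\theta_\fl=v_\fl(s)+O(1)$. Part (1) follows from $\theta_\fl\le\theta_\fm$. In (2), $\Phi\fl$ annihilates $\Phi\eta$, so \eqref{derivative} gives $\|\nabla(\Phi\eta)\|\ll\theta_\fl\|\Phi\eta\|$. At a typical point we also have $\|\nabla(\Phi\eta)\|\asymp e^s\|\Phi\eta\|$.
\end{proof}

\subsection{Attaching subspaces}
The next lemma controls intersections and stabilizers.

\begin{lemma}\label{kernel}
There is an integer $C_0\ge1$ such that the following hold whenever $ct\le s<\infty$, $0\le\kappa<\infty$ and $r\ge\max(1,D(s))$.
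\begin{enumerate}
\item If $\fl$ is an intersection of rational subspaces $\fl_i$ with $H^\kappa_{\fl_i}(s)\le r$, then $H_\fl^\kappa(s)\le C_0r$.
\item If $0\ne\eta\in V_\ZZ$, $[\Phi\eta]_s\le r$ and $\kappa\ge s$, then $\fl=\{Y\in\fg:Y\cdot\eta=0\}$ satisfies $H^\kappa_\fl(s)\le C_0r$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $\fl$ is the kernel of a linear map $T:\fg\to V^{\oplus p}$ with integer matrix. In (1) we can write $\fl=\fl_1\cap\dots\cap\fl_p$, allowing repetitions, and take $TY=(Y\wedge\xi_{\fl_i})_i$. In (2) we take $TY=(Y\cdot\eta,0,\dots,0)$.

The map $\Phi T\Phi^{-1}$ is given by the same formulas, with $\Phi\xi_{\fl_i}$ and $\Phi\eta$ in place of $\xi_{\fl_i}$ and $\eta$. By Lemma \ref{poly}(1) and \eqref{derivative}, we have on $B(x,e^{-s})$
\[
\|\Phi T\Phi^{-1}\|\ll e^r,\qquad\|\Phi T\omega_i\|\ll e^{\kappa+r}.
\]
If $T=0$, then $\fl=\fg$ and $H_\fl^\kappa=0$. Otherwise, let $Y_1,\dots,Y_q$ complete a basis of $\fl\cap\fg_\ZZ$ to a basis of $\fg_\ZZ$. Then $\zeta=TY_1\wedge\dots\wedge TY_q$ is a nonzero element of $R_\ZZ$.

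Let $\tau_1\ge\dots\ge\tau_q$ be the nonzero singular values of $\Phi T\Phi^{-1}$. As $\Phi$ preserves volume on $\fg$, the projections of the $\Phi Y_i$ to $(\Phi\fl)^\perp$ span a parallelepiped of volume $\|\Phi\xi_\fl\|^{-1}$. Therefore
\[
\|\Phi\xi_\fl\|\,\|\Phi\zeta\|=\tau_1\cdots\tau_q.
\]
Moreover,
\[
\|\Phi(\omega_i\wedge\xi_\fl)\|=\|\Phi\xi_\fl\|\,\dist(\Phi\omega_i,\Phi\fl)\le\tau_q^{-1}\|\Phi\xi_\fl\|\,\|\Phi T\omega_i\|.
\]
Hence $\|f_{\xi_\fl,\kappa}\|\,\|\Phi\zeta\|\ll e^{qr}$ on $B(x,e^{-s})$. At a typical point this gives $H^\kappa_\fl(s)\le pr+D(s)+O(1)$.
\end{proof}

A deep excursion into the cusp singles out one subspace.

\begin{lemma}\label{isolated}
An upper bound on $D(\infty)$ confines the lattice $\Phi(x)\ZZ^n$ to a compact set. If $D(\infty)$ is large, there are a rational subspace $\fl$ and a number $\delta\gg D(\infty)$ such that $h_\fl(\infty)\le-\delta$, and $h_{\fl'}(\infty)\ge h_\fl(\infty)+2\delta$ for all rational $\fl'\ne\fl$ of the same dimension.
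\end{lemma}

\begin{proof}
Let $u$ be a shortest nonzero vector of $\Phi(x)\ZZ^n$, and let $\epsilon$ be its length. By Minkowski's second theorem, this lattice has a basis of vectors of length $O(\epsilon^{1-n})$. Hence $D(\infty)\ll\max(1,\log\epsilon^{-1})$. The dual lattice has a nonzero vector $u^*$ of length $O(1)$, and $u(u^*)^T$ is a nonzero element of $\Phi(x)\fg_\ZZ$ of norm $O(\epsilon)$. With Mahler's criterion, this proves the first assertion.

Write $h_\fl$ for $h_\fl(\infty)$. Let $\delta$ be the maximum of $-h_\fl/(j(p-j))$ over all rational $\fl$ of dimension $0<j<p$, and let $\fl$ attain it. The line through the element just found shows that $\delta\gg D(\infty)$ when $D(\infty)$ is large. Let $\fl'\ne\fl$ have dimension $j$, and put $i=j-\dim(\fl\cap\fl')\ge1$. The submodularity of logarithmic covolumes \cite[Lemma 5.6]{EMM} gives
\[
h_\fl+h_{\fl'}\ge h_{\fl\cap\fl'}+h_{\fl+\fl'}\ge-\delta\big(2j(p-j)-2i^2\big)\ge2h_\fl+2\delta.\qedhere
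\]
\end{proof}

\section{Critical scales}
Let $r\ge1$. A pair $(s,t)$ with $s\ge ct$ is \emph{$r$-critical at $x$} if either $s\le ct+r$, or there is a rational subspace $\fl$ such that, at time $t$,
\begin{equation}\label{critical}
h_\fl(ct)\le r\qquad\text{and}\qquad|k_\fl(ct)-s|\le r.
\end{equation}
If $(s,t)$ is $r$-critical and $s'\ge s$, then $(s',t)$ is $(r+s'-s)$-critical.

Only the coarse scale $ct$ enters \eqref{critical}. Many subspaces may satisfy its first condition, and they may change with $t$. Nevertheless the critical pairs are sparse.

\begin{lemma}\label{sparse}
Fix $x\in K$ and $r\ge1$. For each $t$ there are $O(r)$ integers $s$ such that $(s,t)$ is $r$-critical at $x$. For each $s$ there are $O(r)$ integers $t$ such that $(s,t)$ is $r$-critical at $x$.
\end{lemma}

\begin{proof}
Let $Q$ be a large constant, on which the implied constants below do not depend. In either count, only $O(Qr)$ pairs satisfy $s\le ct+r$ or $s\le Qr$. Discard them, and suppose that more than $(p+2)(Qr+1)$ pairs remain. We can then select pairs $(s_i,t_i)$, $0\le i\le p+1$, with subspaces $\fl_i$ as in \eqref{critical}, such that either
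\begin{itemize}
\item the $t_i$ are equal and $s_{i+1}\le s_i-Qr$, or
\item the $s_i$ are equal and $t_{i+1}\ge t_i+Qr$.
\end{itemize}
We claim that there is a constant $\lambda\in(0,1]$ such that, for $i<j$, we have at time $t_i$
\begin{equation}\label{earlier}
h_{\fl_j}(ct_i)\le O(r),\qquad k_{\fl_j}(ct_i)\le\kappa_i+O(r),\qquad\text{where }\kappa_i:=s_i-\lambda Qr\ge0.
\end{equation}

This is clear in the first case. In the second, regard $h_{\fl_j}(ct)$ and $k_{\fl_j}(ct)$ as functions of the real time $t\ge0$. Since $g_t$ is diagonal, each differs by $O(1)$ from a maximum $\psi$ of affine functions whose slopes lie in a fixed finite set. Let $\lambda\in(0,1]$ be a lower bound for the positive slopes. Then
\[
\psi(t_i)\le\max\big(\psi(0),\ \psi(t_j)-\lambda(t_j-t_i)\big).
\]
Also $\psi(0)\le\log\|\xi_{\fl_j}\|+O(1)\le r+O(1)$, by (R1) at time $t_j$. This proves \eqref{earlier}.

Put $\fm_i=\bigcap_{j>i}\fl_j$ for $-1\le i\le p$. Fix $0\le i\le p$, and work at time $t_i$ and scale $ct_i$, where the depth is $O(1)$. By \eqref{max}, \eqref{earlier} and Lemma \ref{kernel}(1), we have $H^{\kappa_i}_{\fm_i}\le O(r)$. Hence
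\[
v_{\fm_i}\le s_i-\lambda Qr+O(r),\qquad\text{whereas}\qquad v_{\fl_i}\ge s_i-2r.
\]
If $Q$ is large, Lemma \ref{speed}(1) shows that $\fm_i\not\subset\fl_i$. Thus $\fm_{-1}\subsetneq\fm_0\subsetneq\dots\subsetneq\fm_p$, which is impossible in dimension $p$.
\end{proof}

\section{Proof of Theorem \ref{main3}}
Let $m\ge1$ be an integer. A \emph{certificate of strength $m$} at $x\in K$ consists of a time $t$, a scale $\sigma\in[ct,\infty)$, an element $\kappa\in\NN\cup\{\infty\}$ and a rational subspace $\fl$, with the following properties.
\begin{itemize}
\item[(a)] The pair $(\sigma,t)$ is $m^3$-critical, and so is $(\kappa,t)$ if $\kappa<\infty$.
\item[(b)] $H_\fl^\kappa(\sigma)\ge H_\fl^\kappa(\infty)+m$.
\item[(c)] For some $\kappa'\in\{\kappa,\infty\}$, at most $\exp(m^{2/3})$ rational subspaces $\fl'$ with $\dim\fl'=\dim\fl$ satisfy $H^{\kappa'}_{\fl'}(\sigma)\le H^{\kappa'}_\fl(\sigma)+\sqrt m$.
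\end{itemize}
Condition (b) says that $x$ is exceptional within its ball of radius $e^{-\sigma}$. Conditions (a) and (c) will allow Alice to list the possible certificates from that ball alone.

\begin{proposition}\label{key}
If the strengths of the certificates at $x$ are bounded, then $\varphi(x)\ZZ^n\in E(F^+)$.
\end{proposition}

\begin{proof}
Put $Q=4(4C_0)^{p+1}$. Fix $t$, and consider the following statement about an integer $r\ge1$.
\begin{quote}
$\mathcal P(r)$: We have $D(\infty)\le r$. Moreover, if $s\ge ct$ and some rational subspace $\fa$ satisfies $h_\fa(\infty)<h_\fa(s)\le r$, then $(s,t)$ is $Qr$-critical.
\end{quote}
If $\Phi\xi$ moves at scale $s$, then $e^s$ is at most the largest operator norm on $V$ of $\partial^\alpha\Phi(x)\circ\Phi(x)^{-1}$, $1\le|\alpha|\le N$. So $s$ is bounded in terms of $t$, and $\mathcal P(r)$ holds when $r$ is large in terms of $t$.

We shall show that $\mathcal P(Qr)$ implies $\mathcal P(r)$ for all $r\ge r_0$, where $r_0$ depends on the bound for the strengths but not on $t$. Then $\mathcal P(r_0)$ holds for every $t$, and Lemma \ref{isolated} gives the proposition. So let $r$ be large and assume $\mathcal P(Qr)$.

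\smallskip
\textbf{Step 1.} We show that $D(\infty)\le r$. Otherwise, take $\fl$ and $\delta\gg r$ from Lemma \ref{isolated}. Since $h_\fl(ct)\ge-O(1)$, there is $\sigma>ct$ with
\[
h_\fl(\sigma)=h_\fl(\infty)+\delta/2<0.
\]
By $\mathcal P(Qr)$, the pair $(\sigma,t)$ is $Q^2r$-critical. Every other rational $\fl'$ of the same dimension has $h_{\fl'}(\sigma)\ge h_{\fl'}(\infty)\ge h_\fl(\sigma)+3\delta/2$. Thus $(t,\sigma,\infty,\fl)$ is a certificate of strength $\lfloor\delta/2\rfloor$. This is impossible for large $r$.

\smallskip
\textbf{Step 2.} Let $s$ and $\fa$ be as in $\mathcal P(r)$. We attach an isolated subspace to them. Put $\kappa=\lceil s\rceil$, and write $H$ for $H^\kappa$. By $\mathcal P(Qr)$, the pair $(\kappa,t)$ is $(Q^2r+1)$-critical. By Step 1 and Lemma \ref{kernel}(2), the stabilizer $\fn=\{Y:Y\cdot\xi_\fa=0\}$ satisfies $H_\fn(s)\le C_0r$.

Put $\rho_j=(4C_0)^{p+1-j}r$. Among the rational subspaces $\fl\subset\fn$ with $H_\fl(s)\le\rho_{\dim\fl}$, choose one of least dimension $j$. Put $\rho=\rho_j$, so that $r\le\rho\le Qr/4$. Then
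\begin{equation}\label{unique}
H_{\fl'}(s)>4\rho\qquad\text{for every rational $\fl'\ne\fl$ of dimension $j$}.
\end{equation}
Indeed, otherwise Lemma \ref{kernel}(1) would give $H_{\fl\cap\fl'}(s)\le4C_0\rho=\rho_{j-1}$, contrary to the minimality of $j$.

Suppose that $H_\fl(ct)\le2\rho$. By \eqref{max}, we have $h_\fl(ct)\le2\rho$ and $k_\fl(ct)\le s+2\rho+O(1)$. Lemma \ref{speed}(2), applied with $\eta=\xi_\fa$, gives
\[
k_\fl(ct)\ge k_\fl(s)\ge s+h_\fl(s)-O(1)\ge s-r-O(1).
\]
So $(s,t)$ is $Qr$-critical, as required.

\smallskip
\textbf{Step 3.} It remains to rule out $H_\fl(ct)>2\rho$. In that case there is $\sigma\in(ct,s)$ with $H_\fl(\sigma)=2\rho$. Note that $h_\fl(\infty)\le H_\fl(\infty)\le\rho$ and $h_\fl(\sigma)\le2\rho$.

Let $\sigma'$ be the least number in $[ct,\sigma]$ with $h_\fl(\sigma')\le2\rho$. Either $\sigma'=ct$, or $h_\fl(\infty)<h_\fl(\sigma')=2\rho\le Qr$. In both cases $(\sigma',t)$ is $Q^2r$-critical, by definition or by $\mathcal P(Qr)$.
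\begin{enumerate}
\item \textbf{Case $\sigma-\sigma'\le r^2$.} The pair $(\sigma,t)$ is $(Q^2r+r^2)$-critical, and $H_\fl(\sigma)\ge H_\fl(\infty)+r$. By \eqref{unique}, every other $\fl'$ of dimension $j$ has $H_{\fl'}(\sigma)>H_\fl(\sigma)+2\rho$. So $(t,\sigma,\kappa,\fl)$ is a certificate of strength $r$, with $\kappa'=\kappa$.

\item \textbf{Case $\sigma-\sigma'>r^2$.} The function $f_{\xi_\fl,\kappa}$ moves at scale $\sigma$. By \eqref{slope}, $H_\fl(\sigma')\ge H_\fl(\infty)+r^2$. The function $\xi\mapsto\exp[\Phi\xi]_{\sigma'}$ is a norm on $V$, and by Step 1 it is at least $e^{-r}$ on nonzero integer vectors. Comparing volumes, the number of $\fl'$ with $h_{\fl'}(\sigma')\le2\rho+r$ is at most
\[
(1+2e^{2\rho+2r})^{\dim V}\le\exp(r^{4/3}).
\]
So $(t,\sigma',\kappa,\fl)$ is a certificate of strength $r^2$, with $\kappa'=\infty$.
\end{enumerate}
Both cases are impossible for large $r$. This proves $\mathcal P(r)$.
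\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
For each integer $s\ge0$, choose a maximal $e^{-s}$-separated set $K_s\subset K$. Given $z\in K_s$ and $m\ge1$, consider the triples $(t,\kappa,\fl)$, with $\kappa\in\NN\cup\{\infty\}$, that have the following two properties at the point $z$.
\begin{itemize}
\item The pair $(s,t)$ is $2m^3$-critical, and so is $(\kappa,t)$ if $\kappa<\infty$.
\item For some $\kappa'\in\{\kappa,\infty\}$, at most $\exp(m^{2/3})$ rational $\fl'$ with $\dim\fl'=\dim\fl$ satisfy $H_{\fl'}^{\kappa'}(s)\le H_\fl^{\kappa'}(s)$.
\end{itemize}
By Lemma \ref{sparse} there are $O(m^6)$ choices of $(t,\kappa)$. Once $t$, $\kappa'$ and the dimension are fixed, the second property leaves at most $\exp(m^{2/3})$ choices of $\fl$. To each triple attach the function $f=f_{\xi_\fl,\kappa}$ of time $t$ and the set
\[
\Delta=\{x\in K:|x-z|\le e^{-s},\ \log\|f(x)\|\le[f]_{z,s}-m/2\}.
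\]
Let $\sD(s,m)$ be the family of all these sets, as $z$ ranges over $K_s$. By Lemma \ref{poly}(1) they are $(s,m)$-obstacles, for a suitable constant $A$. A ball of radius $e^{-s}$ meets $O(m^6\exp(m^{2/3}))$ of them. So Lemma \ref{obstacles} applies.

Suppose that $x$ has a certificate $(t,\sigma,\kappa,\fl)$ of large strength $m$. Put $s=\lceil\sigma\rceil$, and take $z\in K_s$ with $|x-z|\le e^{-s}$. By Lemma \ref{poly}(1), every test function $f$ of time $t$ satisfies
\[
[f]_{z,ct}=[f]_{x,ct}+O(1),\qquad[f]_{z,s}=[f]_{x,\sigma}+O(1).
\]
By (a) and (c), the triple $(t,\kappa,\fl)$ is therefore one of those listed for $z$ and $m$. By (b), $x$ lies in the corresponding member of $\sD(s,m)$.

Hence the points that have certificates of arbitrarily large strength form a negligible set. By Proposition \ref{key}, this set contains every $x\in K$ with an unbounded trajectory.
\end{proof}

\section{Proof of main theorems}
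Write $g_t=b_tha_th^{-1}$, where $\{b_t\}$ is relatively compact, $h\in G$, and $\{a_t\}$ is a diagonal one-parameter group. Replacing $g_t$ by $a_t$ and $M$ by $h^{-1}M$ affects neither the hypotheses nor the conclusions. So we assume that $g_t=\exp(tX)$ with $X$ diagonal.

In any finite-dimensional representation of $G$, let $\pi_+$ and $\pi_0$ be the spectral projections of $X$ for its positive eigenvalues and for the eigenvalue $0$. Put $\pi=\pi_++\pi_0$, so that $g_t\zeta\to0$ if and only if $\pi\zeta=0$. We call a function \emph{flat} at a point if it vanishes to infinite order there.

The following lemma is Kempf's argument \cite{Ke}. For its use in homogeneous dynamics, see \cite{Y,SY}.

\begin{lemma}\label{kempf}
Let $\zeta\ne0$ be a vector in a finite-dimensional real representation of $G$. Then $\{g\in G:\pi g\zeta=0\}$ is covered by finitely many unstable varieties. If $\varphi$ is a $C^\infty$ parametrization of $M$ and $\pi\varphi\zeta$ is flat at $x$, then $\varphi(x)\in M_\infty$.
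\end{lemma}

\begin{proof}
For a traceless $\RR$-diagonalizable matrix $A$, let $\mu(A)$ be the largest eigenvalue of $A$ that occurs in $\zeta$. Then $\pi g\zeta=0$ means $\mu(g^{-1}Xg)<0$, and we may assume that this happens for some $g$.

On the matrices that are diagonal in a given basis, $\mu$ is the maximum of a subset of the weights of the representation. There are finitely many such subsets. So some $A_0$ minimizes $\tr A^2$ subject to $\mu(A)\le-1$. Let $b_1\le\dots\le b_n$ be its eigenvalues. When $b_j<b_{j+1}$, let $W_j$ be the sum of its eigenspaces for $b_1,\dots,b_j$, and let $w_j$ be the corresponding exterior vector.

Let $\pi g\zeta=0$, and let $A$ be a positive multiple of $g^{-1}Xg$ with $\mu(A)\le-1$. The increasing eigenvalue filtration that $A$ defines on a representation depends only on the one it defines on $\RR^n$. Any two filtrations of $\RR^n$ have a common adapted basis. Without changing the filtrations, we may therefore assume that $A=\diag(a_i)$ and $A_0=\diag(b_i)$ in one basis. Among matrices diagonal in this basis, the set $\{\mu\le-1\}$ is convex. The minimality of $A_0$ gives
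\[
0<\tr A_0^2\le\tr AA_0=-\sum_{j<n}(b_{j+1}-b_j)(a_1+\dots+a_j).
\]
So $a_1+\dots+a_j<0$ for some $j$ with $b_j<b_{j+1}$. This means that $g\in Z_{W_j}$.

Thus the polynomial $\prod_j\|\pi gw_j\|^2$ vanishes on $G$ wherever $\|\pi g\zeta\|^2$ does. By {\L}ojasiewicz's inequality, on a compact set a power of the first is at most a constant times the second. If $\pi\varphi\zeta$ is flat at $x$, then $\prod_j\|\pi\varphi w_j\|^2$ is flat at $x$, and hence so is one of its factors.
\end{proof}

Let $\varphi:U\to M$ be a local parametrization. For $l\ge1$ and $x\in U$, consider the linear map
\[
L^l_x:\ R\ni\zeta\longmapsto\big(\pi_0\varphi(x)\zeta,\ (\partial^\alpha(\pi_+\varphi\zeta)(x))_{|\alpha|\le l}\big).
\]
Choose $c>0$ so that $cl$ is smaller than every positive eigenvalue of $X$ on $R$. For $N\ge l$ we then have $[\Phi\zeta]_{x,ct}\ge\log\|L_x^l\zeta\|-O(1)$. Consequently,
\begin{equation}\label{injective}
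\text{(R1) holds on every closed ball at all of whose points $L^l_x$ is injective.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
The implications (4)$\Rightarrow$(1)$\Rightarrow$(2) are clear. If a nonempty open subset of $M$ lies in $Z_W$, it is disjoint from $E_M(\Lambda)$ whenever $W$ is spanned by vectors of $\Lambda$. So (2) implies (3).

Assume (3). Put $N=(\dim R)^2+p(\dim V)^2$ and $\nu=N+2$. By Theorem \ref{main3}, it suffices to find a regular ball inside every nonempty open subset of the domain of a parametrization $\varphi$. Indeed, the images of the interiors of regular balls then form an open dense subset of $M$ as in (4).

\textbf{Step 1.} Let $\mathcal F$ be the span of the coordinates of all the maps $\varphi\zeta$ and $\varphi(\omega_i\wedge\xi)$. It consists of $C^{N+1}$ functions and has dimension at most $N$. It contains the coordinates of all test functions.

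Let $\mathcal F_j(x)$ be the subspace of functions whose $j$-jet at $x$ vanishes. Pass to an open ball $U'$ on which $\dim\mathcal F_j(x)$ is constant for $0\le j\le N$. Since $1\in\mathcal F$, we have $\dim\mathcal F_0(x)<N$. Hence $\mathcal F_j=\mathcal F_{j+1}$ on $U'$ for some $j<N$.

Let $x\mapsto f_x$ be a $C^1$ section of $\mathcal F_j$. Differentiating the identities $(\partial^\alpha f_x)(x)=0$ for $|\alpha|\le j$, and using $f_x\in\mathcal F_{j+1}(x)$, we see that the derivatives of the section lie in $\mathcal F_j(x)$. So $\mathcal F_j(x)$ does not depend on $x\in U'$. Consequently, an element of $\mathcal F$ whose $N$-jet vanishes at one point of $U'$ vanishes on all of $U'$.

Let $K$ be a closed ball with $2K\subset U'$. By compactness,
\[
\|f\|_{C^{N+1}(2K)}\ll\max_{|\alpha|\le N}|\partial^\alpha f(x)|\qquad(f\in\mathcal F,\ x\in K).
\]
As $[f]_{x,0}\le[f]_{x,ct}+Nct$ for test functions $f$, condition (R2) holds on $K$ for every $c>0$.

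\textbf{Step 2.} Let $E=\{\zeta\in R:\pi_+\varphi\zeta=0\text{ on }U'\}$. By Step 1, for $x\in U'$ the kernel of $L_x^N$ is the kernel of $\pi_0\varphi(x)$ on $E$. Suppose that it is nonzero, and let $\zeta_E$ be the exterior product of a basis of $E$. Then $\pi\varphi(x)\zeta_E=0$. By Lemma \ref{kempf} and (3), such points $x$ lie in a closed nowhere dense subset of $U'$. By \eqref{injective}, any small ball outside this subset is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\varphi:U\to M$ be a $C^\infty$ parametrization, and let $\Theta_l(x)$ be the sum of the squares of the maximal minors of $L_x^l$.

\textbf{Step 1.} We show that a closed ball $K$ with $2K\subset U$ on which $\Theta_l$ has no zero is regular. By \eqref{injective}, (R1) holds with one value of $c$ for all $N\ge l$. Let $b$ bound the absolute values of the eigenvalues of $X$ on $R$. If $f$ is the test function attached to a unit vector, then $\|f\|\gg e^{-bt}$ and $\|\partial^\alpha f\|\ll_\alpha e^{bt}$ on $2K$. So (R2) holds as soon as $Nc\ge2b$.

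\textbf{Step 2.} Let $\varphi(x)\notin M_\infty$. We show that some $\Theta_l$ is not flat at $x$. Let $E$ be the space of those $\zeta\in R$ for which $\pi_+\varphi\zeta$ is flat at $x$. For large $l$, this is the kernel of the second component of $L_x^l$. If $E=0$, then $\Theta_l(x)\ne0$.

Otherwise, let $\zeta_1,\dots,\zeta_e$ be a basis of $E$, with exterior product $\zeta_E$. The functions $\pi\varphi\zeta_E$ and $\pi_0\varphi\zeta_1\wedge\dots\wedge\pi_0\varphi\zeta_e$ have the same Taylor series at $x$. By Lemma \ref{kempf} this series is nonzero.

Now replace the entries of $L^l$ by their Taylor series at $x$, and work over the fraction field of the ring of formal power series. The second component vanishes on $E$. It is injective on a complement of $E$, because its value at $x$ is. The first component is injective on $E$, as we have just seen. So some maximal minor has a nonzero Taylor series, and $\Theta_l$ is not flat at $x$.

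\textbf{Step 3.} Let $\varphi(x)\notin E_M(\Lambda)\cup M_\infty$. By Step 2, for some $l$, either $x$ is a zero of finite order of $\Theta_l$, or $\Theta_l(x)\ne0$. The points of the first kind form a negligible set, by Lemma \ref{zeros}. So do those of the second kind, by Step 1 and Theorem \ref{main3} applied to countably many balls. This proves the first assertion.

If $M$ is connected and analytic, then $M_\infty$ is empty unless $M$ lies in some $Z_W$. In the latter case $E_M(\Lambda)$ is empty whenever $W$ is spanned by vectors of $\Lambda$, and such lattices are dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rational}]
By Theorem \ref{main2} we may assume that $M\subset Z_W$. Put $j=\dim W$. The linear span of $\{\bigwedge^jg:g\in M\}$ is defined over $\QQ$, and so is $\pi$. Hence the nonzero space
\[
\{w\in\textstyle\bigwedge^j\RR^n:\pi gw=0\text{ for all }g\in M\}
\]
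contains a nonzero integer vector $w$. For every $g\in M$ we have $g_tgw\to0$, so $g_tg\ZZ^n$ diverges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{matrices}]
Let $g_t$ be as in \eqref{weights}, and let $W$ and $w$ be as in the introduction.

(1) The coordinates of $u_Yw$ are linear combinations of $1$ and the minors of $Y$. For generic $Y$, the space $u_YW$ is in general position with respect to $\{0\}\times\RR^b$. Then $u_Yw$ has a nonzero coordinate whose index set contains, or is contained in, $\{1,\dots,a\}$. Such a coordinate is expanded by $g_t$. So some coordinate of $\pi u_Yw$ is a nontrivial combination of $1$ and the minors. By hypothesis it is nowhere flat on $M$, and Theorem \ref{main2} applies.

(2) The matrix $g_tu_{xI_a}$ preserves each plane $P_i=\RR e_i+\RR e_{a+i}$ and has determinant $1$ on it. Let $W_i$ be the projection of $W\cap(P_1+\dots+P_i)$ to $P_i$, with exterior vector $w_i$. Then
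\[
\|g_tu_{xI_a}w\|\gg\prod_i\|g_tu_{xI_a}w_i\|.
\]
The $i$-th factor is constant if $\dim W_i\ne1$. Otherwise it tends to infinity for all but at most one $x$. So the line $\{u_{xI_a}:x\in\RR\}$ lies in no unstable variety. Apply Theorem \ref{main2} with $\Lambda=u_A\ZZ^{2a}$.
\end{proof}

\begin{remark}\label{c1}
Theorem \ref{main1} fails for $C^1$ curves when $n=3$. Take $(a,b)=(2,1)$ and equal weights in \eqref{weights}. An unstable variety meets the plane $\{u_Y\}$ in at most a line. The set $\Bad(\br,\bs)$ is a countable union of closed sets $S_i$, each disjoint from all rational lines.

The functions in $C^1[0,1]$ whose graphs miss $S_i$ form an open set. This set is dense: interpolate a given function by a fine polygon with rational vertices, and round off the corners at a very small scale. By Baire's theorem, a generic $C^1$ function is affine on no interval and has a graph disjoint from $\Bad(\br,\bs)$. This graph satisfies (3) but not (2).
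\end{remark}

\begin{thebibliography}{BFKRW}

\bibitem[ABRS]{ABRS} M. Aka, E. Breuillard, L. Rosenzweig and N. de Saxc\'e, \emph{Diophantine approximation on matrices and Lie groups}, Geom. Funct. Anal. 28 (2018), 1--57.

\bibitem[AGK]{AGK} J. An, L. Guan and D. Kleinbock, \emph{Bounded orbits of diagonalizable flows on $\SL_3(\RR)/\SL_3(\ZZ)$}, Int. Math. Res. Not. (2015), 13623--13652.

\bibitem[BNY1]{BNY1} V. Beresnevich, E. Nesharim and L. Yang, \emph{$\Bad(\mathbf w)$ is hyperplane absolute winning}, Geom. Funct. Anal. 31 (2021), 1--33.

\bibitem[BNY2]{BNY2} V. Beresnevich, E. Nesharim and L. Yang, \emph{Winning property of badly approximable points on curves}, Duke Math. J. 171 (2022), 2841--2880.

\bibitem[BS]{BS} E. Breuillard and N. de Saxc\'e, \emph{A subspace theorem for manifolds}, arXiv:2101.04055.

\bibitem[BFKRW]{BFKRW} R. Broderick, L. Fishman, D. Kleinbock, A. Reich and B. Weiss, \emph{The set of badly approximable vectors is strongly $C^1$ incompressible}, Math. Proc. Cambridge Philos. Soc. 153 (2012), 319--339.

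\bibitem[DM]{DM} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993), 91--137.

\bibitem[DS]{DS} S. Datta and L. Shao, \emph{Hyperplane winning for bad in manifolds}, arXiv:2610.12037.

\bibitem[EMM]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998), 93--141.

\bibitem[FSU]{FSU} L. Fishman, D. Simmons and M. Urba\'nski, \emph{Diophantine approximation and the geometry of limit sets in Gromov hyperbolic metric spaces}, Mem. Amer. Math. Soc. 254 (2018).

\bibitem[GW]{GW} L. Guan and W. Wu, \emph{Bounded orbits of certain diagonalizable flows on $\SL_n(\RR)/\SL_n(\ZZ)$}, Trans. Amer. Math. Soc. 370 (2018), 4661--4681.

\bibitem[Ke]{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978), 299--316.

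\bibitem[Kl]{Kl} D. Kleinbock, \emph{Flows on homogeneous spaces and Diophantine properties of matrices}, Duke Math. J. 95 (1998), 107--124.

\bibitem[KM1]{KM1} D. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996), 141--172.

\bibitem[KM2]{KM2} D. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998), 339--360.

\bibitem[KW]{KW} D. Kleinbock and B. Weiss, \emph{Values of binary quadratic forms at integer points and Schmidt games}, Contemp. Math. 631 (2015), 77--92.

\bibitem[LMMS]{LMMS} E. Lindenstrauss, G. Margulis, A. Mohammadi and N. Shah, \emph{Quantitative behavior of unipotent flows and an effective avoidance principle}, J. Anal. Math. 153 (2024), 1--61.

\bibitem[SY]{SY} N. Shah and P. Yang, \emph{Equidistribution of expanding degenerate manifolds in the space of lattices}, arXiv:2112.13952.

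\bibitem[W1]{W1} C. Wu, \emph{$\Bad(\br;\bs)$ is hyperplane absolute winning}, arXiv:2609.22016.

\bibitem[W2]{W2} C. Wu, \emph{Bounded orbits on homogeneous spaces and bounded geodesics on locally symmetric spaces}, arXiv:2610.24979.

\bibitem[Y]{Y} P. Yang, \emph{Equidistribution of expanding translates of curves and Diophantine approximation on matrices}, Invent. Math. 220 (2020), 909--948.

\end{thebibliography}

\end{document}
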